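\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{mainth}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{subclaim}{Subclaim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Attractors of rational maps and recurrent critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact set of zero area which attracts a positive area
subset of the Julia set of a rational map contains a recurrent critical
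point. More precisely, a forward invariant subset of the Julia set has
full area in the sphere, or has upper density one at a recurrent critical
point, or is absorbed, up to a null set, by a set of recurrent points on
which the map is injective. No puzzle and no assumption on the critical
orbits is needed. The proof combines a counting argument of Benjamini and
Schramm with a hyperbolic area estimate for iterates close to the identity.
\end{abstract}

\section{Introduction}

\noindent Let $f$ be a rational map of degree $d\geqslant 2$ with Julia set
$J$. The limit set of the orbit of $x$ is denoted by $\omega(x)$, and $x$
is \emph{recurrent} if $x\in\omega(x)$. By a recurrent critical point we
always mean one in $J$. We write $\Lambda$ for the union of the limit sets
of these critical points. A compact set $K$ \emph{attracts} $x$ if
$\omega(x)\subset K$, as in Milnor's theory of attractors \cite{Mi}.

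Julia sets can have positive area \cite{BC}, \cite{AL}, so one asks where a
typical orbit in $J$ goes. Lyubich \cite{Ly-1} showed that it is attracted
by the postcritical set when $J\neq\hC$. Blokh, Mayer and Oversteegen
sharpened this as follows.

\begin{theoremA}[\cite{BMO}]
Either $\omega(x)\subset\Lambda$ for almost every $x\in J$, or $J=\hC$,
almost every orbit is dense, and $f$ is conservative and ergodic.
\end{theoremA}

This bounds $\omega(x)$ from above only. The set $\Lambda$ may have many
compact invariant subsets which contain no critical point and are not
expanding, and Theorem A does not prevent them from being attractors. For
interval maps there is a classical bound from below.

\begin{theoremB}[\cite{Ma-1}, see also \cite{GSS}]
For a $C^2$ map of a compact interval, the limit set of almost every point
contains a critical point or is a non-repelling periodic orbit.
\end{theoremB}

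Blokh and Lyubich based their description of the attractors of interval
maps on a finer fact: invariant sets of positive measure become dense near
critical points. See \cite{BL} and \cite{Ly-2}.

For rational maps, results of this kind have needed additional structure.
Blokh and Misiurewicz \cite{BM} identified the typical limit sets of graph
critical maps. Cheraghi \cite{Ch} did so for quadratic polynomials with a
neutral fixed point of high type. For maps with a puzzle, see \cite{CDKS}.
The difficulty in general is that the pull-back of a small disk may grow a
long thin finger, and meet a critical point far from the orbit along which
it is pulled back. As far as we know, it has remained open whether a null
set attracting a positive area subset of $J$ must contain a critical point.

We answer this question for all rational maps. A measurable set $E$ has
\emph{upper density one} at $c$ if
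$$\limsup_{r\to0}\frac{\mathrm{area}(E\cap D(c,r))}{\mathrm{area}(D(c,r))}=1 .$$

\begin{mainth}
Let $f$ be a rational map of degree $\geqslant2$. There is a forward
invariant Borel set $Z\subset J$, consisting of recurrent points and on
which $f$ is injective, with the following property. For every measurable
$E\subset J$ with $f(E)\subset E$, at least one of the following holds.
\begin{enumerate}
\item[(1)] $E$ has full area in $\hC$.
\item[(2)] $E$ has upper density one at a recurrent critical point.
\item[(3)] Almost every point of $E$ is eventually mapped into $Z$.
\end{enumerate}
\end{mainth}

\begin{corollary}\label{cor1}
Let $K$ be a compact set containing no recurrent critical point. Then
almost every point of $J$ attracted by $K$ is eventually mapped into $K$.
In particular, every compact set of zero area which attracts a positive
area subset of $J$ contains a recurrent critical point, and a family of
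pairwise disjoint such sets has at most $2d-2$ members.
\end{corollary}

The set $Z$ is contained in $\Lambda$ up to a null set. So when $\Lambda$
has zero area, (3) just says that $E$ is null. We do not prove that $Z$ is
always null. Lim \cite{Li} has shown that forward invariant subsets of $J$
on which $f$ is injective are conservative, and he asks whether they have
zero area.

The proof uses two tools. The first is the argument of Benjamini and
Schramm \cite[Lemma 2.3]{BS} that a finite planar set looks sparse from
most places and scales. We apply it to the critical values of an iterate.
It gives pull-backs of bounded degree as long as the images of a small disk
do not repeat themselves. The second is the hyperbolic area of the sphere
punctured along the critical orbits. Gauss--Bonnet estimates of this kind
were used by Ye \cite{Ye} to exclude wandering domains, and also in
\cite{Li}. We combine them with a summation of Schwarzian derivatives, in
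the manner of Denjoy, to treat disks whose images do repeat.

In section 2 we introduce rescaled iterates and deduce the Main Theorem from
Proposition \ref{prop1} and the Main Proposition. These are proved in
sections 3 and 4. Section 5 contains the consequences for limit sets.

\section{Definitions and preliminary results}

\noindent Write $\D_r=\{|\zeta|<r\}$ and $\D=\D_1$. The set $\CV(f^n)$ of
critical values of $f^n$ increases with $n$ and has at most $(2d-2)n$
points. Let $M$ be the product of the local degrees of $f$ at its critical
points. A map is \emph{$M$-valent} if it takes no value more than $M$ times.

\begin{definition}
(1) A \emph{frame} is a M\"obius map $A(\zeta)=O(a\zeta)$, where $O$ is a
rotation of the sphere and $a>0$. Its \emph{center} is $A(0)$ and its
\emph{size} is $a$. We put $A_r(\zeta)=A(r\zeta)$.

(2) If $0$ is not a critical point of $f^nA$, let $A^n$ be the frame with
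the same value and derivative at $0$ as $f^nA$. The \emph{rescaled iterate}
is
$$\varphi_n=(A^n)^{-1}f^nA,\qquad \varphi_n(0)=0,\quad \varphi_n'(0)=1 .$$

(3) An iterate $g=f^p$, $p\geqslant1$, is an \emph{$\varepsilon$-return}
for $A$ if $|A^{-1}gA(\zeta)-\zeta|\leqslant\varepsilon$ on $\D$.
\end{definition}

Fix $\varepsilon_0=10^{-6}$. Let $Z_0$ be the set of $y\in J$, outside the
grand orbits of the critical points, such that the frames of size $2^{-i}$
centered at $y$ have a $2\varepsilon_0$-return for all large $i$. Put
$Z=\bigcup_{n\geqslant0}f^n(Z_0)$. This is a forward invariant Borel set.

\begin{lemma}\label{lemZ}
Every point of $Z$ is recurrent, and $f$ is injective on $Z$.
\end{lemma}

\begin{proof}
All small frames centered at $y\in Z_0$ have $4\varepsilon_0$-returns. A
fixed iterate is almost linear near $y$ and commutes with these returns.
So all small frames centered at a point of $Z$ have $10^{-5}$-returns. In
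particular this point is recurrent.

Let $y,y'\in Z$ and $f(y)=f(y')=w$. Take small frames at $y$ and $y'$ with
the same image frame $B$, and take $10^{-5}$-returns $g=f^p$, $g'=f^{p'}$
for them. Both are $10^{-4}$-returns for $B_{1/2}$. Let $w_1$, $w_1'$ be
the unique preimages of $w$ in $B(\D_{1/4})$ under $g$, $g'$. The point
$w_1$ is the $f$-image of the $g$-preimage of $y$ near $y$. Hence
$f^{p-1}(w_1)=y$, and likewise $f^{p'-1}(w_1')=y'$. Choose
$u\in B(\D_{1/8})$ with $g'(u)=w_1$. Then $g'(g(u))=w$, so $g(u)=w_1'$.
Therefore $y=f^{p+p'-1}(u)=y'$.
\end{proof}

Until the end of section 4, \emph{$E\subset J$ is a forward invariant
measurable set for which (1) and (2) of the Main Theorem fail}. Then $E$
has full area in no disk. Indeed, such a disk would lie in $J$, and its
images would cover the sphere.

We shall argue with sequences. Frames and times depend on an index
$k\to\infty$, which is suppressed, and the size of the initial frame $A$
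tends to $0$. Radii, domains and paths in $\C$ are fixed unless stated
otherwise. We pass to subsequences freely, by a diagonal process when there
are countably many requirements. Assertions are meant for large $k$, and
maps converge locally uniformly. A sequence of subsets of $\hC$ is
\emph{small} if the diameters tend to $0$. Moving the center of $A$ to
$A(\zeta)$, with $\zeta$ bounded, changes the coordinate by an
asymptotically affine map. So the statements below can be used at any such
center.

\begin{definition}
(1) $A$ is \emph{full on} an open set $\Omega\subset\C$ if
$\mathrm{area}(L\setminus A^{-1}(E))\to0$ for every compact
$L\subset\Omega$. It is \emph{full} if it is full on $\C$.

(2) A time $n$ is \emph{admissible} for $A$ if, on some fixed disk $\D_r$,
$A$ is full and $f^nA$ is univalent.

(3) The frames $A^j$, $j\in I$, have \emph{multiplicity at most $L$} if for
every frame $B$ there are at most $L$ indices $j\in I$ such that $A^j$ has
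center in $B(\D)$ and size within a factor $2$ of that of $B$. The
multiplicity is \emph{bounded} if $L$ can be taken independent of $k$.
\end{definition}

Since $f(E)\subset E$, fullness passes to images:

\begin{enumerate}
\item[(F)] If $A$ is full on a domain $\Omega$ and $B^{-1}f^nA$ converges
on $\Omega$ to a non-constant holomorphic function $\varphi$, then $B$ is
full on $\varphi(\Omega)$.
\end{enumerate}
A frame which is full on an open subset of full measure of $\Omega$ is
clearly full on $\Omega$.

\begin{lemma}\label{lemsmall}
(1) Let $n$ be admissible for $A$, let $f^nA$ be univalent on $\D_r$, and
let $j\leqslant n$. Then $f^jA(\D_{r'})$ is small for $r'<r$, uniformly in
$j$, and $\varphi_j$ converges on $\D_r$ to a univalent holomorphic
function.

(2) Let the size of $B$ tend to $0$, let $B(\D_{1/2})$ meet $J$, and let
$\psi$ be a univalent branch of $f^{-n}$ on $B(\D)$. Then $\psi B(\D_r)$ is
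small for $r<1$.
\end{lemma}

\begin{proof}
Let $h:\D\to\hC$ be univalent and let $f$ be injective on $h(\D)$. Then $h$
omits a continuum whose diameter is bounded below in terms of $f$. So these
maps $h$, and the maps $fh$, form a normal family. This applies to $f^jA$
and to $\psi B$.

In (1), a non-constant limit of $f^jA$ would give a disk in which $E$ has
full area. So every limit is constant. Then $\varphi_j$ has no poles on
$\D_{r'}$, and the Koebe theorem applies. In (2), a non-constant limit
would give a fixed disk meeting $J$ whose image under $f^n$ is small. This
is impossible.
\end{proof}

\begin{lemma}\label{lemfill}
(1) Let $\Gamma$ be a sequence of Jordan curves in $\hC$ with $f^j(\Gamma)$
small, uniformly for $0\leqslant j\leqslant n$. Then the same holds for the
small domain $V$ bounded by $\Gamma$.

(2) Let $n$ be admissible for $A$ and let $\Gamma\subset\C$ be a Jordan
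curve. Suppose that, near $\Gamma$, $A$ is full and $\varphi_n$ converges
to a holomorphic function without critical points. Then (1) applies to
$A(\Gamma)$, and $\varphi_n$ converges inside $\Gamma$ to a holomorphic
function.

(3) Let $n$ be admissible for $A$ and let $A$ be full on a domain
$\Omega\ni0$. If $\varphi_n$ has bounded valence on each compact subset of
$\Omega$, then it converges on $\Omega$ to a holomorphic function.
\end{lemma}

\begin{proof}
(1) Let $\delta\to0$ bound the diameters of the sets $f^j(\Gamma)$. Suppose
$f^j(V)$ lies in a closed disk of radius $\delta$. Then $f^{j+1}(V)$ has
diameter $O(\delta)$ and its boundary lies in $f^{j+1}(\Gamma)$. So it also
lies in a closed disk of radius $\delta$.

(2) Cover $\Gamma$ by finitely many disks on which $\varphi_n$ is univalent
and use Lemma \ref{lemsmall}(1). By (1), $\varphi_n$ has no pole inside
$\Gamma$. Now use the maximum principle.

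(3) The preimages of $0,1,\infty$ accumulate only on a discrete subset of
$\Omega$. Outside it, $\varphi_n$ converges spherically by Montel's
theorem. The limit is meromorphic and non-constant, since it is univalent
near $0$. Apply (2) to small circles around the poles and the exceptional
points.
\end{proof}

The next lemma uses the familiar fact that a small pull-back meets a
non-recurrent critical point at most once, compare \cite{Ma-2}.

\begin{lemma}\label{lemdeg}
Let $n$ be admissible for $A$. Suppose that $A$ is full and
$\varphi_n\to\varphi$ on a domain $\Omega\ni0$. Let $V$ be a Jordan domain
with $\overline V\subset\Omega$, which $\varphi$ maps properly onto a round
disk, with degree $\ell$ and without critical points on $\partial V$. Then
$\ell\leqslant M$. If $\ell>1$, there are $j<n$ and a bounded sequence
$\zeta$ such that $f^jA(\zeta)$ is a non-recurrent critical point in $J$.
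\end{lemma}

\begin{proof}
Let $V_k\to V$ be the corresponding component for $\varphi_n$ and let
$\Delta_j=f^jA(V_k)$. These sets are small by Lemma \ref{lemfill}. Each is
a component of the preimage of the next. By descending induction,
$\Delta_j$ is a topological disk containing at most one critical point.
The product of the local degrees at the critical points met for $j<n$
is $\ell$.

Suppose that a critical point $c$ lies in $\Delta_j$. By Lemma
\ref{lemfill}(3), $\varphi_j$ converges on $\Omega$. By (F), $A^j$ is full
near the limit of $(A^j)^{-1}(c)$. So $E$ has upper density one at $c$.
Hence $c\in J$ and $c$ is not recurrent. If also $c\in\Delta_{j'}$ with
$j'>j$, then $f^{j'-j}(c)\to c$, a contradiction. Thus each critical point
is met at most once.
\end{proof}

\begin{lemma}\label{lemrepeat}
Let $N$ be admissible for $A$, with $f^NA$ univalent on $\D_r$, and let
$I\subset[0,N]$. If the frames $A^j$, $j\in I$, have unbounded
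multiplicity, there are $j<j'$ in $I$ such that
$(f^jA)^{-1}f^{j'}A\to\id$ on $\D_r$.
\end{lemma}

\begin{proof}
Take a frame $B$ for which the number of indices in Definition 2(3) tends
to infinity. By Lemma \ref{lemsmall}, the corresponding maps $B^{-1}f^jA$
approach a compact family of univalent functions on $\D_r$. So two of them
have the same limit.
\end{proof}

The Main Theorem rests on the following two statements.

\begin{prop}\label{prop1}
Let $A$ be full, let $N$ be admissible, and let the frames $A^j$,
$0\leqslant j\leqslant N$, have bounded multiplicity. Let $T(R)$ be the
largest $n\leqslant N$ such that $f^nA$ is $M$-valent on $\D_R$. Suppose
that $1\leqslant m\leqslant N$ and that $N-T(R)=O(m)$ for each fixed $R$.
Then there is $n\in[N-m/2,N]$ such that $\varphi_n$ converges on $\C$ to a
polynomial of degree at most $M$.
\end{prop}

\begin{mainprop}
There is $\delta>0$ with the following property. Let $A$ be a frame of size
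at most $\delta$ such that
$\mathrm{area}(\D_{1/\delta}\setminus A^{-1}(E))\leqslant\delta$. If $A$ has
an $\varepsilon_0$-return, then so does $A_{1/2}$.
\end{mainprop}

\noindent{\it Proof of the Main Theorem}

Suppose that (3) also fails. By Egorov's theorem there is $F\subset E$ of
positive area such that the orbits of its points avoid $Z$ and the critical
grand orbits, and the density of $E$ in $D(y,r)$ tends to $1$ as $r\to0$,
uniformly for $y\in F$. Let $x\in F$ be a density point of $F$.

Let $t_i$ be the largest $n$ such that $f^n$ is $M$-valent on
$D(x,2^{-i})$. It is finite because $x\in J$, and it increases to infinity.
Put $w_i=t_{i+1}-t_i$. There is a sequence $i\to\infty$ such that
$w_i\geqslant1$ and $w_{i-l}\leqslant w_i$ for each fixed $l\geqslant0$.
Indeed, take the record values if $(w_i)$ is unbounded, and the indices
where $w_i$ equals its upper limit otherwise. Put $m=w_i$ and $N=t_{i+1}$.

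We first find a frame for which $N$ is admissible. Let $A'$ be a frame with
$A'(\D)=D(x,2^{-i-1})$. The $M$-valent maps $f^NA'$ converge on $\D$ outside
a finite set. The limit is constant, since $E$ has full area in no disk. So
$f^NA'(W)$ is small for some disk $W\subset\D$. Rescale the target so that
the image of the concentric half of $W$ contains $0$ and has diameter $1$.
By Montel's theorem and the maximum principle, the resulting $M$-valent
holomorphic functions converge on $W$ to a non-constant limit. Hence
$f^NA'$ is univalent on some fixed disk $W'\subset W$.

The image under $A'$ of the concentric half of $W'$ contains a point
$y\in F$. Let $A$ be a frame centered at $y$ with the same size as $A'$.
Then $A$ is full and $N$ is admissible. For each $R$ there is $l$ with
$A(\D_R)\subset D(x,2^{l-i})$, and so $N-T(R)\leqslant(l+1)m$.

Suppose that the frames $A^j$, $j\leqslant N$, have bounded multiplicity.
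Proposition \ref{prop1} gives $n>t_i$ such that $f^n$ is $M$-valent on
$A(\D_4)\supset D(x,2^{-i})$. This contradicts the definition of $t_i$.

So the multiplicity is unbounded. By Lemma \ref{lemrepeat} there are
$j<j'\leqslant N$ with $(A^j)^{-1}f^{j'-j}A^j\to\id$ near $0$. If $r\to0$
slowly enough, $(A^j)_r$ has an $\varepsilon_0$-return. By the Koebe
theorem and the choice of $F$, all the frames $(A^j)_{r'}$ with
$r'\leqslant r$ satisfy the size and area assumptions of the Main
Proposition. Fix a large $k$ and apply it repeatedly. We find that every
frame $(A^j)_{r'}$, $r'\leqslant r$, has a $2\varepsilon_0$-return. Thus
$f^j(y)\in Z_0$, contrary to the choice of $F$. \qed

\section{Polynomial limits of rescaled iterates}

\noindent In this section we prove Proposition \ref{prop1}. The first lemma
adapts \cite[Lemma 2.3]{BS}.

\begin{lemma}\label{lemBS}
Let $N$ be admissible for $A$ and let $I\subset[0,N]$ be a set of at least
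$cm$ integers, where $c>0$ is fixed. Suppose that the frames $A^j$,
$j\in I$, have bounded multiplicity. Then there is $n\in I$ such that, for
every integer $l\geqslant1$, the sets $(A^n)^{-1}(\CV(f^{lm}))$ converge to
a countable compact subset of $\hC$.
\end{lemma}

We call such a time $n$ \emph{typical}.

\begin{proof}
The sizes of the frames tend to $0$ uniformly. Working in the coordinates
$z$ and $1/z$, we may treat them as affine maps. Let $P$ be a finite set
and $s\geqslant1$. Call $j$ \emph{$(R,s)$-crowded} if every disk of radius
$1/R$ misses more than $s$ points of $(A^j)^{-1}(P)\cap\D_R$. We show that
at most $C(R)\#P/s$ indices are crowded.

Take finitely many translated dyadic systems of squares, and split each
into subsystems by keeping every $t$-th generation, with $t=t(R)$ large.
This can be done so that every $A^j(\D_R)$ lies in a square of comparable
size, belonging to one of the subsystems, whose children have diameter less
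than $1/R$ in the coordinate of $A^j$. By bounded multiplicity, each square
is used by a number of indices bounded in terms of $R$.

Call a square heavy if it contains more than $s$ points of $P$. The square
of a crowded index is heavy. Either it has two heavy children, or its
non-heavy children together contain more than $s$ points. In one
subsystem, the squares of the first kind are no more numerous than the
minimal heavy squares, so there are at most $\#P/s$ of them. A point lies
in a non-heavy child of at most one heavy square, so the same bound holds
for the second kind. This proves the estimate.

Now $\#\CV(f^{lm})\leqslant(2d-2)lm$. For integers $l,R\geqslant1$, choose
$s(l,R)$ so that at most $2^{-l-R-1}\#I$ indices are $(R,s(l,R))$-crowded
for this set. We can then choose $n\in I$ which, for each fixed pair
$(l,R)$, is not crowded when $k$ is large. Let $Y_l$ be the Hausdorff limit
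of $(A^n)^{-1}(\CV(f^{lm}))$. For every $R$, all but finitely many points
of $Y_l\cap\D_R$ lie in a closed disk of radius $1/R$. So $Y_l$ has at most
one accumulation point in $\C$, and it is countable.
\end{proof}

\begin{lemma}\label{lemext}
Let $n$ be admissible for $A$ and let $A$ be full on a domain $\Omega\ni0$.
Suppose that the sets $(A^n)^{-1}(\CV(f^n))$ accumulate only on a countable
compact set $Y\ni\infty$.

(1) If $\Omega=\C$, then $\varphi_n$ converges on $\C$ to a polynomial of
degree at most $M$.

(2) In general, either $A^n$ is full, or $\varphi_n$ converges on $\Omega$
to a holomorphic function.
\end{lemma}

\begin{proof}
The set $X=\hC\setminus Y$ is a domain. Suppose that a branch $\psi$ of
$\varphi_n^{-1}$ converges near a point of $X$ to a univalent function with
values in $\Omega$. It can be continued along any path in $X$, through a
finite chain of disks. By Lemma \ref{lemsmall}(1), the maps $f^jA\psi$,
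$j\leqslant n$, have constant limits on the first disk. They belong to the
normal family in the proof of that lemma, so they have constant limits on
all the disks. By the Koebe theorem, $\psi$ converges along the path to a
locally univalent holomorphic function. The same is true of
$\varphi_j\psi$ if it holds on the first disk.

(1) Let $\psi$ be the branch near $0$. Take a large circle
$\sigma=\partial\D_R\subset X$ and a path in $X\cap\D_R$ from a point near
$0$ to $\sigma$. Continue $\varphi_j\psi$ along this path and then around
$\sigma$. It closes up after $\ell_j$ turns, where $\ell_n=1$ and
$\ell_{j+1}\leqslant\ell_j\leqslant d\ell_{j+1}$. Let $j$ be the largest
index with $\ell_j>M$, or $j=0$ if there is none. Then
$\ell_j\leqslant dM$.

The lift of $\sigma$ therefore converges to a Jordan curve $\Gamma$. Near
$\Gamma$, the map $(A^n)^{-1}f^{n-j}A^j$ converges to a locally univalent
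function $\Phi$. Since $\psi$ converges along the same path and $A$ is full
on $\C$, (F) shows that $A^j$ is full near $\Gamma$. By Lemma
\ref{lemfill}(2), applied to $A^j$, the convergence extends to the interior
$V$ of $\Gamma$. The limit $\Phi:V\to\D_R$ is proper of degree $\ell_j$.

The domain $V$ contains the lift of the connecting path, and hence $0$.
The set $V\setminus\Phi^{-1}(Y)$ is connected and has full measure in $V$.
Each of its points is reached by continuation along a path in $X$. So, as
before, $A^j$ is full on $V$. Lemma \ref{lemdeg} gives $\ell_j\leqslant M$.
Hence $j=0$.

As $R\to\infty$, the domains $V$ increase to a simply connected domain
which the limit of $\varphi_n$ maps properly onto $\C$, with degree at most
$M$. This domain must be $\C$, and the limit is a polynomial.

(2) Fix a countable basis of disks in $\Omega$. We may assume that on each
of them $\varphi_n$ either converges to a holomorphic function or has no
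subsequence that does. Let $U$ be the component containing $0$ of the union
of the disks of the first kind, and let $\varphi$ be the limit on $U$.
Assume $U\neq\Omega$.

Suppose first that there are $z_i\in U$ with
$z_i\to y\in\partial U\cap\Omega$ and $\varphi(z_i)\to w\in X$. For each
large $i$, the branch of $\varphi_n^{-1}$ at $z_i$ converges to a univalent
function $\psi_i$ on a fixed disk about $w$. The image of $\psi_i$, as far
as it stays in $\Omega$, lies in $U$. Since $y\notin U$, the Koebe
one-quarter theorem gives $\psi_i'(w)\to0$. Hence, for any given path in
$X$ starting at $w$, the continuation of $\psi_i$ stays in $\Omega$ when
$i$ is large. It then stays in $U$. So $\varphi(U)\supset X$, and $A^n$ is
full by (F).

Otherwise $\varphi(z)$ tends to $Y$ as $z\to\partial U\cap\Omega$. We show,
by an argument of Rad\'o type, that this is impossible. Take
$y\in\partial U\cap\Omega$ and a closed disk $\Delta\subset X$. There is a
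disk $W\subset\Omega$ about $y$ such that $\varphi$ omits $\Delta$ on
$U\cap W$. Let $\mu$ be a M\"obius map with pole at the center of $\Delta$,
and write $Y=\{y_1,y_2,\dots\}$. The function
$$u=\sum_i2^{-i}\log|\mu\circ\varphi-\mu(y_i)|$$
is subharmonic on $U\cap W$, is not identically $-\infty$, and tends to
$-\infty$ at $\partial U\cap W$. Extended by $-\infty$, it is subharmonic on
$W$. So $W\setminus U$ has zero capacity, and hence zero length. Some small
circle about $y$ therefore lies in $U$ and avoids the critical points of
$\varphi$. Lemma \ref{lemfill}(2) gives $y\in U$, a contradiction.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop1}}

We may assume that $\theta(R)=\lim\,(N-T(R))/m$ exists for every integer
$R$. It is finite and non-decreasing. We first show that for each $R$ there
is a time $a$ such that
\begin{equation}\label{restart}
a\leqslant T(R),\qquad N-a=O(m),\qquad A^a\text{ is full}.
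\end{equation}
By (F), $A^a$ is full whenever $\varphi_a$ converges on $\C$ to an entire
function.

If $\theta$ is bounded, take $a=T(R_k)$, where $R_k\to\infty$ so slowly
that $N-a=O(m)$. Then $\varphi_a$ converges on $\C$ by Lemma
\ref{lemfill}(3).

If $\theta$ is unbounded, choose $R'>R$ with $\theta(R')>\theta(R)$. By
Lemma \ref{lemBS} there is a typical time $a\in(T(R'),T(R)]$. Let $R''>R'$
and $b=T(R'')$. By Lemma \ref{lemfill}(3), $\varphi_b$ converges on
$\D_{R''}$, and $A^b$ is full on the image $\Omega$ of the limit. Since
$a-b=O(m)$, Lemma \ref{lemext}(2) applies to $A^b$, the time $a-b$ and
$\Omega$. So either $A^a$ is full, or $\varphi_a$ converges on $\D_{R''}$.
If the latter holds for all $R''$, then $A^a$ is again full. This proves
(\ref{restart}).

Let $n\in[N-m/2,N]$ be typical. Fix $R$ and take $a$ as in
(\ref{restart}). If $n\leqslant a$, then $\varphi_n$ is $M$-valent on
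$\D_R$. If $n>a$, then $(A^n)^{-1}f^{n-a}A^a$ converges to a polynomial of
degree at most $M$, by Lemma \ref{lemext}(1). As $\varphi_a$ is $M$-valent
and converges on $\D_R$, the map $\varphi_n$ is $M^2$-valent on $\D_{R-1}$.
This holds for all $R$. By Lemma \ref{lemfill}(3), $\varphi_n$ converges to
an entire function of finite valence, that is, to a polynomial. Its degree
is at most $M$ by Lemma \ref{lemdeg}. \qed

\section{Proof of the Main Proposition}

\noindent We need two lemmas on returns. The first says that a return
determines the past of an orbit.

\begin{lemma}\label{lempast}
Let $A$ and $A'$ be full near $0$, and let $g=f^p$ be a $10^{-3}$-return for
both. Suppose that $f^nA$ and $f^{n'}A'$ are univalent on $\D$, that
$n\geqslant n'$, and that $f^nA(0)=f^{n'}A'(0)$. Then $f^{n-n'}A(0)=A'(0)$.
\end{lemma}

\begin{proof}
Suppose $n'\geqslant1$ and put $w=f^nA(0)$. There is $\zeta$ with
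$|\zeta|\leqslant10^{-3}$ and $gA(\zeta)=A(0)$. The point $w_1=f^nA(\zeta)$
satisfies $g(w_1)=w$ and $f^{p-1}(w_1)=f^{n-1}A(0)$. By Lemma
\ref{lemsmall} and the Koebe theorem,
$$w_1\in A^n(\D_{1/10})\subset f^nA(\D_{1/2}),$$
and $g$ is injective on the last set because it commutes with $f^n$. Define
$w_1'$ from $A'$ in the same way. The disks $A^n(\D_{1/10})$ and
$(A')^{n'}(\D_{1/10})$ are concentric, and $g$ is injective on the larger
one. So $w_1=w_1'$, and $f^{n-1}A(0)=f^{n'-1}A'(0)$. The estimates are
uniform in the times, so we can repeat this step $n'$ times.
\end{proof}

Let $X_p=\hC\setminus(\CV(f^{2p})\cup\{0,1,\infty\})$, with its hyperbolic
metric. By the Gauss--Bonnet formula, its area is at most $8\pi dp$. For a
frame $B$, let $\rho(B)$ be the infimum over $\D$ of the density of this
metric in the coordinate $B$. If $B$ has size at most $1$, its size is
$O(\rho(B))$.

\begin{lemma}\label{lemhyp}
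There is $c_0>0$ with the following property. Let $B$ be a frame of size at
most $1$ such that $B(\D_{1/4})$ meets $J$, and let $g=f^p$ be a
$10^{-3}$-return for $B$. If $\rho=\rho(B)\leqslant c_0$, then $G=B^{-1}gB$
is holomorphic and univalent on $\D_{c_0/\rho}$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $c_0\to0$. Let $\psi$ be the branch
of $G^{-1}$ close to the identity on $\D_{1/2}$. Let $\D_R$ be the largest
disk to which it extends as a univalent meromorphic function; $R$ depends
on $k$. If $\rho R$ is bounded below, apply Lemma \ref{lemsmall}(2) to
$B_{R'}$ with $R'=\sqrt{c_0}/\rho$. It shows that $\psi$ has no pole on
$\D_{R'/2}$. By the Koebe theorem, $G$ is holomorphic and univalent on
$\D_{R'/20}$, a contradiction. So $\rho R\to0$.

Replace $B$ by $B_R$, whose size tends to $0$. Now $\psi$ is univalent on
$\D$, with $|\psi(0)|\leqslant10^{-2}$ and $|\psi'(0)-1|\leqslant10^{-2}$.
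By maximality, $G$ has a critical value $v_k\to v$ on the unit circle. The
hyperbolic density tends to $0$ at some point of $\D_2$. So the punctures
of $X_p$, in this coordinate, cannot have three distinct limit points. They
accumulate only at $v$ and $\infty$.

By Lemma \ref{lemsmall}(2), the maps $f^jB\psi$, $j\leqslant p$, have
constant limits. As in Lemma \ref{lemext}, this persists along every path
in $\C\setminus\{v\}$, and $\psi$ converges along the path. Let $\ell$ be
the number of turns after which the lift of the circle $|w-v|=3$ closes.

Suppose $\ell=1$. By Lemma \ref{lemfill}(1), $G$ is holomorphic inside the
lifted curve. It maps the interior conformally onto $\{|w-v|<3\}$. This
contradicts the maximality of $R$.

So $\ell\geqslant2$, and $\psi$ is injective on the $\ell$-fold cover of any
fixed round annulus about $v$. If $\ell$ is constant, the limit of $\psi$ is
a univalent function of $(w-v)^{1/\ell}$ on $\C\setminus\{0\}$. If
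$\ell\to\infty$, it is a univalent entire function of $\log(w-v)$. Hence
the limit is
$$\psi(w)=\psi(0)-v\psi'(0)\,\frac{(1-w/v)^s-1}{s},\qquad |s|\leqslant\frac12,$$
where the fraction means $\log(1-w/v)$ if $s=0$. The equation $\psi(w)=v$
says that the fraction equals a number within $1/10$ of $-1$. This has a
solution $w\in\C\setminus\{v\}$ on some branch. By Hurwitz's theorem,
$G(v_k)\to w$. But $G(v_k)$ is a puncture, since
$f^p(\CV(f^p))\subset\CV(f^{2p})$. This is a contradiction.
\end{proof}

\noindent{\it Proof of the Main Proposition}

If the statement is false, there is a full sequence of frames $A$ with
$\varepsilon_0$-returns $g=f^p$ such that
\begin{equation}\label{none}
A_{1/2}\text{ has no $\varepsilon_0$-return.}
\end{equation}
Put $\gamma=A^{-1}gA$. For a disk $D\subset\C$, let $N(D)$ be the largest
$n$ such that $f^nA$ is univalent on $D$. It is finite because $A(D)$ meets
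$J$. Put $N=N(\D_{3/4})$. Since $\gamma^2$ is univalent on $\D_{3/4}$, we
have $N\geqslant2p$.

\begin{claim}\label{c1}
The frames $A^j$, $j\leqslant N$, have bounded multiplicity. We have
$N(\D_R)\geqslant N/2$ for every $R$, and $\gamma$ converges on $\C$ to an
affine map. Moreover, every polynomial given by Proposition \ref{prop1} for
$A$, or for $A$ with its center moved a bounded distance, has degree one.
\end{claim}

\begin{proof}
If the multiplicity is unbounded, Lemma \ref{lemrepeat} gives $j<j'$ with
$\eta=(f^jA)^{-1}f^{j'}A\to\id$ on $\D_{3/4}$. Apply Lemma \ref{lempast} to
the frames ten times smaller than $A$ centered at $A(\zeta)$ and
$A(\eta(\zeta))$, for $|\zeta|\leqslant3/5$. It gives
$A^{-1}f^{j'-j}A=\eta$ on $\D_{3/5}$, contrary to (\ref{none}).

Proposition \ref{prop1}, with $m=N$, now gives $n\geqslant N/2\geqslant p$
such that $\varphi_n$ converges to a polynomial. By Lemma \ref{lemfill}(3),
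$\varphi_p$ converges on $\C$, and hence so does $\gamma$.

Suppose that some rescaled iterate converges to a polynomial of degree at
least $2$. Lemma \ref{lemdeg} gives a non-recurrent critical point
$c=f^jA(\zeta)$ with $\zeta$ bounded. Then $f^p(c)=f^jA(\gamma(\zeta))$, and
$\gamma(\zeta)$ is bounded. Since $f^jA(\D_R)$ is small by Lemma
\ref{lemfill}(2), we get $f^p(c)\to c$, a contradiction. This proves the
last assertion. In particular $\varphi_n\to\id$, and the remaining
assertions follow.
\end{proof}

\begin{claim}\label{c2}
Let $D_0\supset\D$ be a disk, and suppose that $A^{-1}f^qA$, $q\geqslant1$,
converges on $\C$ to an invertible affine map. Then it is impossible that
$N(D_0)-N(\D_R)=O(q)$ for every large $R$.
\end{claim}

\begin{proof}
We have $q\leqslant N(D_0)\leqslant N$. If the estimate holds, apply
Proposition \ref{prop1} with final time $N(D_0)$ and $m=q$. By Claim
\ref{c1}, we get $n\geqslant N(D_0)-q/2$ such that $f^nA$ is univalent on
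every $\D_R$. Then $f^{n+q}A=f^nA\circ(A^{-1}f^qA)$ is univalent on $D_0$.
This is absurd, since $n+q>N(D_0)$.
\end{proof}

Let $\lambda\zeta+b$ be the limit of $\gamma$. If $|\lambda|<1$, then $g$
maps $A(\D_R)$ into itself for large $R$, although this disk meets $J$. If
$|\lambda|=1$ and $\lambda\neq1$, a suitable fixed power of $g$ contradicts
(\ref{none}). If $|\lambda|>1$, let $D_0$ be a large disk centered at the
fixed point. For each $R$ there is $l$ with $\D_R\subset\gamma^l(D_0)$. So
$N(\D_R)\geqslant N(D_0)-lp$, contrary to Claim \ref{c2}. Hence $\lambda=1$.
By (\ref{none}), and after rotating the coordinate,
$$\gamma(\zeta)\to\zeta+b,\qquad \varepsilon_0/2\leqslant b\leqslant\varepsilon_0 .$$
In particular, Lemma \ref{lempast} can be used on disks of radius between
$1/10$ and $1$ anywhere in a bounded part of $\C$.

\begin{claim}\label{c3}
$N(D)<3N$ for every disk $D$ of radius $1$.
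\end{claim}

\begin{proof}
Suppose not, and move the center of $A$ to the center of $D$. If the
multiplicity of the image frames is unbounded on $[0,3N]$, it is unbounded
on an interval of length $N/2$. Lemmas \ref{lemrepeat} and \ref{lempast}
then give $1\leqslant q\leqslant N/2$ with $A^{-1}f^qA\to\id$ on a subdisk
of $D$. By Claim \ref{c1}, $\varphi_q\to\id$ on $\C$. So
$A^{-1}f^qA\to\id$ on $\C$, contrary to (\ref{none}).

Thus Proposition \ref{prop1} applies with final time $3N$ and $m=N$. It
gives $n>N$ such that $f^nA$ is univalent on every $\D_R$. This contradicts
the definition of $N$.
\end{proof}

\begin{claim}\label{c4}
There is $q\geqslant1$ such that $\eta=A^{-1}f^qA$ converges on $\C$ to a
translation by a non-real number $b'$.
\end{claim}

\begin{proof}
Fix a large integer $L$. For $1\leqslant\nu\leqslant L$ put
$$\zeta_\nu=3\nu\sqrt{-1},\qquad D_\nu=D(\zeta_\nu,1),\qquad D_\nu'=D(\zeta_\nu,b/10).$$
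Consider the sets $W(\nu,n)=f^nA(D_\nu')$ with
$0\leqslant n\leqslant N(D_\nu)$.

\begin{subclaim}
There is $c_1>0$, independent of $L$, such that for every $\nu$ and every
$0\leqslant j<p$, the hyperbolic areas in $X_p$ of the sets $W(\nu,n)$ with
$n\equiv j\pmod p$ add up to at least $c_1$.
\end{subclaim}

\begin{proof}
Let $\chi_s=f^{j+sp}A$, so that $\chi_{s+1}=g\chi_s=\chi_s\gamma$. Let $S_s$
be the supremum on $D_\nu$ of the modulus of the Schwarzian derivative
$S\chi_s$. By Claim \ref{c1}, $S_0\to0$. If $S_s\leqslant10^{-3}$, then
$\chi_s$ is univalent on $D_\nu$ by Nehari's criterion, so
$j+sp\leqslant N(D_\nu)$. Hence there is a first $s^*$ with
$S_{s^*}>10^{-3}$.

Fix $s<s^*$. Let $B$ be the frame for which $\chi=B^{-1}\chi_s$ satisfies
$\chi(\zeta_\nu)=0$ and $\chi'(\zeta_\nu)=10$. By Lemma \ref{lemsmall} and
the Koebe theorem, $g$ is a $10^{-3}$-return for $B$. Also $B(\D_{1/4})$
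meets $J$, because $A$ is full. Put $\rho_s=\rho(B)$. The hyperbolic area
of $W(\nu,j+sp)$ is at least an absolute constant times $\rho_s^2$. So it
suffices to bound $\sum_{s<s^*}\rho_s^2$ from below. We may assume that
every $\rho_s$ is less than a small constant $\rho_*$, depending only on
$c_0$.

By Lemma \ref{lemhyp}, $G=B^{-1}gB$ satisfies
$$|G''/G'|\leqslant C\rho_s,\qquad |SG|\leqslant C\rho_s^2\qquad\text{on }\D_{20}.$$
We check that $\chi(D_\nu)\subset\D_{20}$. Put $u=\chi''/\chi'$. By the
Koebe theorem, $|u|\leqslant6$ on $D(\zeta_\nu,2b)$. Differentiating
$G\chi=\chi\gamma$ gives
$$u(\gamma(\zeta_\nu))-u(\zeta_\nu)=O(\rho_s)+o(1).$$
On the other hand,
\begin{equation}\label{riccati}
u'=\tfrac12u^2+S\chi,\qquad |S\chi|\leqslant10^{-3}.
\end{equation}
Since $b\leqslant10^{-6}$, the difference quotient of $u$ between
$\zeta_\nu$ and $\gamma(\zeta_\nu)$ is within $2\cdot10^{-3}$ of
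$u(\zeta_\nu)^2/2$. Since $b\geqslant\varepsilon_0/2$, this gives
$|u(\zeta_\nu)|\leqslant1/10$ if $\rho_*$ is small. Integrating
(\ref{riccati}) along radii, we get $|u|\leqslant1/5$ on $D_\nu$. So
$|\chi'|\leqslant13$ on $D_\nu$, and $\chi(D_\nu)\subset\D_{13}$.

The chain rule for the Schwarzian derivative now gives
$S_{s+1}\leqslant S_s+169\,C\rho_s^2$. Summing over $s<s^*$ gives the
required lower bound.
\end{proof}

The areas of all the sets $W(\nu,n)$ add up to at least $c_1Lp$, while
$X_p$ has area at most $8\pi dp$. If $L$ is large, some point lies in seven
of these sets. By Claim \ref{c3}, two of the seven times differ by at most
$N/2$. So there are distinct pairs $(\nu,n)$, $(\nu',n')$ and points
$\zeta\in D_\nu'$, $\zeta'\in D_{\nu'}'$ with
$$f^nA(\zeta)=f^{n'}A(\zeta'),\qquad 0\leqslant q=n-n'\leqslant N/2 .$$
By Lemma \ref{lempast}, $\eta=A^{-1}f^qA$ sends $\zeta$ to $\zeta'$. As the
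pairs are distinct, $q\geqslant1$.

By Claim \ref{c1}, $\varphi_q\to\id$, and $\eta$ is the composition of
$\varphi_q$ with a M\"obius map. Moreover $\eta$ sends $\gamma^l(\zeta)$ to
$\gamma^l(\zeta')$ for $l=0,1,2$. Hence $\eta$ converges to the translation
by $b'=\lim(\zeta'-\zeta)$. If $\nu=\nu'$, then $|b'|\leqslant b/5$, contrary
to (\ref{none}). So $\nu\neq\nu'$, and $b'$ is not real.
\end{proof}

Put $m=\max(p,q)$. Choose $D_0=\D_{R_0}$ so large that every unit disk has
a translate by the lattice $\mathbb Zb+\mathbb Zb'$ inside $\D_{R_0-1}$. For
a unit disk $D$, there are then fixed words $\tau_1$, $\tau_2$ in $\gamma$
and $\eta$, with non-negative exponents, such that
$\tau_1(D)\subset\tau_2(D_0)$. Write $\tau_i=A^{-1}f^{t_i}A$, where
$t_i=O(m)$. If $f^{n+t_2}A$ is univalent on $D_0$, then $f^nA$ is univalent
on $\tau_1(D)$, and so $f^{n+t_1}A$ is univalent on $D$. Hence
$$N(D)\geqslant N(D_0)-O(m).$$

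Given $R$, apply this to finitely many unit disks. We obtain
$n\geqslant N(D_0)-O(m)$ such that $f^nA$ is univalent on every disk of
radius $1/2$ centered in $\D_R$. By Lemma \ref{lempast} with $n'=n$, the map
$f^nA$ is injective on $\D_R$. So $N(D_0)-N(\D_R)=O(m)$ for every large
$R$. This contradicts Claim \ref{c2} for the iterate $f^m$, and the Main
Proposition is proved. \qed

\section{Limit sets of typical points}

\noindent We now drop the standing assumption on $E$ and apply the Main
Theorem.

\begin{Theorem}
Let $f$ be a rational map of degree $\geqslant2$. The set $Z\setminus\Lambda$
has zero area. For almost every $x\in J$, at least one of the following
holds.

(1) $\omega(x)=\hC$.

(2) $\omega(x)$ contains a recurrent critical point.

(3) $f^n(x)\in Z$ for some $n\geqslant0$. In this case
$f^n(x)\in\omega(x)$.
\end{Theorem}

\begin{proof}
In the first case of Theorem A, almost every $y\in Z$ satisfies
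$y\in\omega(y)\subset\Lambda$. In the second case, the forward invariant
set $Z$ is null or has full area in $\hC$. The latter is impossible, since
$f$ is injective on $Z$.

Let $U$ be a non-empty finite union of disks from a countable basis, and
suppose that $U$ contains all the recurrent critical points. The set $E_U$
of points of $J$ whose orbits avoid $U$ is closed and forward invariant. It
satisfies neither (1) nor (2) of the Main Theorem. So almost all of its
points are eventually mapped into $Z$. If $\omega(x)$ is not the sphere and
contains no recurrent critical point, then some image of $x$ lies in one of
the countably many sets $E_U$. Since preimages of null sets are null, the
result follows.
\end{proof}

\noindent{\it Proof of Corollary \ref{cor1}}

If $\omega(x)\subset K$, then (2) above is excluded, and each of (1) and (3)
puts an image of $x$ in $K$. If $K$ is null, so is the union of its
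preimages. Finally, $f$ has at most $2d-2$ critical points. \qed

\medskip
When $\Lambda$ is null, so is $Z$. Together with Theorem A this gives the
following.

\begin{corollary}
Suppose that the limit sets of the recurrent critical points of $f$ have
zero area.

(1) Every forward invariant subset of $J$ of positive area has full area in
$\hC$ or has upper density one at a recurrent critical point. In
particular, if $J\neq\hC$ and $J$ has upper density less than one at each
recurrent critical point, then $J$ has zero area.

(2) Almost every orbit in $J$ is dense in $\hC$ or accumulates on a
recurrent critical point.

(3) If $f$ has exactly one recurrent critical point $c$, then $\omega(x)$
equals $\hC$ or $\omega(c)$ for almost every $x\in J$.
\end{corollary}

\begin{remark}
A positive answer to Lim's question \cite{Li} would remove the hypothesis
from this corollary. Such an answer cannot be purely local, since
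holomorphic germs can have hedgehogs of positive area \cite{Bi}. Also,
Corollary \ref{cor1} bounds only the number of pairwise disjoint
attractors. It does not bound the number of ergodic components, because two
invariant sets might have density close to one near the same critical point
on different scales.
\end{remark}

\end{document}
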